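\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\covol}{covol}

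\begin{document}
\title{Rank and Invertibility of Polynomials in Random Permutations via Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a matrix over the group algebra $K[F]$ of a free group, and let $Q(\sigma)$ be obtained by substituting independent uniform $n\times n$ permutation matrices for the generators. Over every field $K$, we prove that with high probability $Q(\sigma)$ has rank $\rho(Q)n-O(\log n)$, where $\rho(Q)$ is the inner rank. Thus L\"uck approximation holds for random covers in every characteristic, with the optimal error term.

Over $\C$ we solve the singularity problem for every square matrix $Q$, extending the theorem of Huang, M\'esz\'aros and Nguyen--Wood on random regular graphs. On vectors of sum zero there are asymptotically only three causes of singularity: $Q$ is not full, it has a cyclotomic factor, or it has a self-dual factor which imposes a parity condition.

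The proofs combine an entropy inequality with the duality of Seidel, Ernst-West and Puder between the algebraic extensions of the row and column spaces of $Q$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a free group with basis $B=\{b_1,\dots,b_r\}$, let $K$ be a field, and write $\A=K[F]$. A homomorphism $\sigma\colon F\to S_n$ turns a $k\times m$ matrix $Q$ over $\A$ into a $kn\times mn$ matrix $Q(\sigma)$ over $K$: each group element is replaced by its permutation matrix. Throughout, $\sigma$ is uniformly random, so the permutations $\sigma_b=\sigma(b)$, $b\in B$, are independent and uniform. Adjacency matrices of random regular graphs and of random lifts arise in this way, and so do the boundary maps of random covers.

Over $\C$, the singular values of $Q(\sigma)$ are well understood on the macroscopic scale. In particular, Bordenave and Collins \cite{BC19} proved that there are no nontrivial outliers. This paper concerns two exact questions which such results leave open. What is the rank of $Q(\sigma)$, in particular in positive characteristic? When is $Q(\sigma)$ invertible? The first is the approximation problem of L\"uck \cite[Problem 0.2 and Sec.~2.2]{Luc16}, posed for random covers. The second is the general form of the singularity problem for random regular graphs, raised by Frieze \cite{Fri14} and Vu \cite{Vu14}. We answer both, for every $Q$.

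\subsection{The Rank}

\begin{defn}
The \emph{inner rank} $\rho(Q)$ is the least $t$ such that $Q$ is the product of a $k\times t$ matrix and a $t\times m$ matrix over $\A$. An $m\times m$ matrix is \emph{full} if its inner rank is $m$.
\end{defn}

Clearly $\rk Q(\sigma)\le\rho(Q)n$ for every $\sigma$. Our first result says that this bound is nearly attained.

\begin{thm}\label{thm:rank}
For every field $K$ and every matrix $Q$ over $K[F]$ there is a constant $C$ such that, for all $n\ge2$ and $t\ge0$,
\[
\mathbb{P}\bigl(\rk Q(\sigma)<\rho(Q)n-C\log n-t\bigr)\le2^{-t}.
\]
\end{thm}

The logarithm is necessary, as the nullity of $\sigma_b-1$ is the number of cycles of $\sigma_b$. Applying the theorem to boundary maps gives the following.

\begin{cor}\label{cor:betti}
Let $X$ be a finite connected CW-complex with a homomorphism $\pi_1X\to F$, and let $X_\sigma$ be the $n$-sheeted cover induced by $\sigma$. Let $c_j$ be the number of $j$-cells and $\partial_j$ the boundary matrices over $K[F]$, and put $\beta_j=c_j-\rho(\partial_j)-\rho(\partial_{j+1})$. There is a constant $C$ such that, with probability at least $1-n^{-2}$,
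\[
0\le b_j(X_\sigma;K)-n\beta_j\le C\log n.
\]
\end{cor}

In characteristic zero $\beta_j$ is an $L^2$-Betti number \cite{Lin93}, and the weaker error term $o(n)$ follows from L\"uck's approximation theorem and its extensions \cite{Luc94,JZ19}. In positive characteristic, approximation theorems are known for amenable groups \cite{LLS11} and for special towers, such as $p$-adic analytic ones \cite{BLLS14}. Rank formulas over arbitrary fields are also known for several ensembles of sparse matrices, such as those with prescribed row and column degrees \cite{CEGHR23} and adjacency matrices of Erd\H{o}s--R\'enyi graphs \cite{HMZ23}. For a general $Q$ in positive characteristic, to our knowledge, even the error term $o(n)$ is new. We stress that Theorem \ref{thm:rank} is about random covers, and makes no assertion about a prescribed tower.

\subsection{Invertibility}

Now let $K=\C$. The constant vectors contribute a deterministic block to $Q(\sigma)$, so we consider the complementary representation $\std$ on the vectors of sum zero.

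The adjacency matrices of random $d$-regular graphs and digraphs, $d\ge3$, are invertible with high probability. This was proved by Huang \cite{Hua21}, M\'esz\'aros \cite{Mes20} and Nguyen--Wood \cite{NW18}, in work covering the various models. For general $Q$, the theorem of \cite{BC19} applies when $Q$ is invertible in the reduced $C^*$-algebra of $F$. Without this assumption, several obstructions appear.

\begin{example}\label{ex:intro}
Let $x,y\in B$ be distinct.
\begin{enumerate}
\item The element $x+y=x(1+x^{-1}y)$ is singular whenever $\sigma(x^{-1}y)$ has a cycle of even length.
\item The element $x-x^{-1}+y-y^{-1}$ acts on $\std$ as a skew-symmetric matrix, so it is singular whenever $n$ is even.
\item Let $O$ be a real $2\times2$ rotation matrix with nonzero entries, and let $Q=O-\mathrm{diag}(x,y)$. If $\sigma_x$ and $\sigma_y$ have opposite signs, then $O^{-1}\mathrm{diag}(\sigma_x,\sigma_y)$ acts on $\std^2$ as an orthogonal map with determinant $-1$. The dimension is even, so it fixes a vector and $Q$ is singular.
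\end{enumerate}
\end{example}

We show that every obstruction is of one of these kinds. To say so we need the factorization theory of $\A$.

\begin{defn}
For a $k\times m$ matrix $Q$, let $L_Q\le\A^m$ be the left submodule spanned by its rows, and let $N_Q=\A^m/L_Q$. Let $\iota(Q)$ be obtained by transposing $Q$ and inverting all group elements.
\begin{enumerate}
\item Full matrices $P$ and $P'$ are \emph{stably associated} if $N_P\cong N_{P'}$.
\item An \emph{atom} is a full non-invertible matrix which is not a product of two non-invertible square matrices.
\item An atom is \emph{cyclic} if it is stably associated to $u-\lambda$, where $1\ne u\in F$ is not a proper power and $\lambda\in K^*$. It is \emph{cyclotomic} if, moreover, $\lambda$ is a root of unity.
\item An atom $P$ is \emph{self-dual} if it is stably associated to $\iota(P)$.
\end{enumerate}
\end{defn}

Every full non-invertible matrix is a product of atoms, which are unique up to order and stable association \cite[Chap.~3]{Coh06}. A matrix which is not full is always singular. So it suffices to treat atoms. Write $\epsilon_i\in\mathbb{F}_2$ for the parity of the permutation $\sigma_{b_i}$.

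\begin{thm}\label{thm:atoms}
Let $P$ be an atom over $\C[F]$.
\begin{enumerate}
\item If $P$ is cyclotomic, the nullity of $P(\sigma)$ on $\std$ tends to infinity in probability.
\item Otherwise there is a linear form $\ell_P$ on $\mathbb{F}_2^{1+r}$ such that, with probability tending to $1$, this nullity equals $\ell_P(n-1,\epsilon_1,\dots,\epsilon_r)\in\{0,1\}$. The form $\ell_P$ is zero unless $P$ is self-dual.
\end{enumerate}
\end{thm}

The form is given explicitly in Theorem \ref{thm:sheaf}. Since the $\epsilon_i$ are independent uniform bits, we obtain:

\begin{cor}
Let $Q$ be a square matrix over $\C[F]$. Along the even $n$, and along the odd $n$, the probability that $Q(\sigma)$ is invertible on $\std$ converges to $0$ or to a power of $\frac12$. Along the odd $n$, the limit is positive if and only if $Q$ is full and has no cyclotomic factor. If $Q$ is full and has neither a cyclotomic nor a self-dual factor, both limits are $1$.
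\end{cor}

\subsection{Entropy and Duality}

As in \cite{Hua21,Mes20,NW18}, we count kernel vectors over a finite field, and reach characteristic zero by letting the prime grow. For a general $Q$, the exponential rate of the count is the maximum of a difference of entropies. We compute this maximum in Theorem \ref{thm:entropy}: it is attained by a uniform distribution on a subspace.

The finer count needed for Theorem \ref{thm:atoms} rests on the duality of Seidel, Ernst-West and Puder \cite{SEWP25}, a variant of a duality of Cohn \cite[Chap.~5]{Coh06}. It was introduced to decide primitivity in $K[F]$, and it enters here in three ways. First, sparse kernel vectors of $P$ are controlled by the same combinatorial condition as equidistributed kernel vectors of its dual. Second, each hidden conservation law for the kernel of $P$ defines a map to the dual, and the entropy inequality forces this map to be linear. Third, a nonzero linear map to the dual is a self-duality, and this produces the parity condition.

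\subsection{Paper Organization and Notation}

Section \ref{sec:modules} recalls the duality, and Section \ref{sec:sheaves} transfers it to finite-dimensional linear algebra. Section \ref{sec:entropy} proves the entropy inequality, from which Section \ref{sec:rank} deduces Theorem \ref{thm:rank}. Section \ref{sec:equality} treats the case of equality and the conservation laws. Section \ref{sec:count} counts kernel vectors, and Section \ref{sec:proof} proves Theorem \ref{thm:atoms}. Some open questions are collected in Section \ref{sec:questions}.

Modules are left modules, $B^\pm=B\cup B^{-1}$, and $\Ent$ denotes Shannon entropy. The space $K^n$ is an $\A$-module through $(gy)(i)=y(\sigma(g)^{-1}i)$.

\section{Extensions, Atoms and Duality}\label{sec:modules}

By theorems of Cohn and Lewin \cite{Coh06,Lew69}, submodules of free $\A$-modules are free, of well-defined rank. Consequently, finitely generated submodules of finitely presented modules are finitely presented. Moreover,
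\[
\chi(\A^m/L)=m-\rk L
\]
is an invariant of finitely presented modules, additive in short exact sequences. For every module $Y$, the kernel of $Q$ on $Y^m$ is $\Hom(N_Q,Y)$.

An \emph{extension} of $L_Q$ is a finitely generated $L$ with $L_Q\le L\le\A^m$. It is \emph{algebraic} if no proper direct summand of $L$ contains $L_Q$. Taking a basis of $L$ as the rows of a matrix $Q''$ gives a factorization $Q=Q'Q''$. The column space of $Q'$ depends only on $L$, and is the \emph{$Q$-dual} $L^{*Q}$.

\begin{thm}[{\cite[Secs.~3 and 4]{SEWP25}}]\label{thm:duality}
The map $L\mapsto\iota(L^{*Q})$ is a rank-preserving, inclusion-reversing bijection from the algebraic extensions of $L_Q$ to those of $L_{\iota(Q)}$.
\end{thm}

\begin{prop}\label{prop:atoms}
\begin{enumerate}
\item The maximum of $\chi$ over the finitely presented quotients of $N_Q$ is $m-\rho(Q)$.
\item A full matrix $P$ is an atom if and only if $N_P\ne0$ and $\chi(N_P/J)<0$ for every finitely generated submodule $J\ne0,N_P$.
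\item If $P$ is an atom then so is $\iota(P)$, and the isomorphism type of $N_{\iota(P)}$ depends only on that of $N_P$.
\end{enumerate}
\end{prop}

\begin{proof}
An extension of rank $t$ gives a factorization through $t$. Conversely, the rows of the right factor in such a factorization span an extension of rank at most $t$. This proves (1).

If $P$ is full of size $m$, its factorizations $P=P'P''$ into square matrices come from the extensions $L$ of rank $m$. Here $P'$ is invertible exactly when $L=L_P$, and $P''$ is invertible exactly when $L=\A^m$. This proves (2).

Extensions of minimal rank are algebraic, so Theorem \ref{thm:duality} shows that $\iota(P)$ is full and has exactly two extensions of rank $m$. Finally, the rows of $P$ are independent, so $N_{\iota(P)}$ is $\mathrm{Ext}^1(N_P,\A)$, made into a left module by $\iota$.
\end{proof}

\section{Sheaves and Their Duals}\label{sec:sheaves}

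In this section we replace $Q$ by a system of equations which involve only neighboring points of the Schreier graph of $\sigma$. We use Friedman's language of sheaves on graphs \cite{Fri15}, for the graph with one vertex and $r$ loops. Stability is meant in the sense of King \cite{Kin94}.

\subsection{Sheaves}

\begin{defn}
A \emph{sheaf} $\Sh$ consists of finite-dimensional $K$-spaces $W$ and $E_b=E_{b^{-1}}$, $b\in B$, and linear maps $\pi_h\colon W\to E_h$, $h\in B^\pm$. It is \emph{onto} if every $\pi_h$ is surjective. A \emph{subsheaf} consists of subspaces $U\le W$ and $U_b=U_{b^{-1}}\le E_b$ with $\pi_hU\le U_h$. Put
\[
\chi(\Sh)=\dim W-\sum_{b\in B}\dim E_b,\qquad \exc(\Sh)=\max_{\U\le\Sh}\chi(\U).
\]
The sheaf is \emph{stable} if it is nonzero and onto, $\chi(\Sh)=0$, and $\chi(\U)<0$ for every subsheaf $\U\ne0,\Sh$.
\end{defn}

Let $Q_\Sh$ be the matrix over $\A$ with block rows $\pi_b-b\,\pi_{b^{-1}}$, and let $N(\Sh)=N_{Q_\Sh}$. This module is generated by $V=W^*$, subject to the relations $\pi_b^*\alpha=b\cdot\pi_{b^{-1}}^*\alpha$ for $\alpha\in E_b^*$. We write $V_h=\pi_h^*E_h^*$, and $\Sol(\Sh,Y)=\Hom(N(\Sh),Y)$. In particular, $\Sol(\Sh,K^n)$ is the space of maps $x\colon\{1,\dots,n\}\to W$ with
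\begin{equation}\label{eq:sol}
\pi_b\,x(\sigma_bi)=\pi_{b^{-1}}\,x(i)\qquad\text{for all }i\text{ and all }b\in B.
\end{equation}

\begin{lem}\label{lem:present}
\begin{enumerate}
\item Every finitely presented module is $N(\Sh)$ for some onto sheaf $\Sh$.
\item If $\Sh$ is onto, then $\chi(N(\Sh))=\chi(\Sh)$, and $V$ embeds in a finite-dimensional quotient module of $N(\Sh)$.
\item Let $\Sh$ be onto and let $u=h_1\cdots h_\ell\ne1$ be cyclically reduced. If $y\in N(\Sh)$ satisfies $uy=\lambda y$ with $\lambda\in K^*$, then $(h_1\cdots h_{j-1})^{-1}y\in V_{h_j}$ for $1\le j\le\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $N$ have generators $e_j$ and relations supported in the ball of radius $R$ of $F$. Let $V\le N$ be spanned by the elements $ge_j$ with $|g|\le R$. Put $W=V^*$ and $E_b=(V\cap bV)^*$. Let $\pi_b$ and $\pi_{b^{-1}}$ be the transposes of the maps $y\mapsto y$ and $y\mapsto b^{-1}y$ from $V\cap bV$ to $V$. There is a natural map $N(\Sh)\to N$. By induction on $|g|\le R$, the product $g\cdot e_j$ computed in $N(\Sh)$ equals the element $ge_j$ of $V$. So the relations of $N$ hold in $N(\Sh)$, and the map is an isomorphism.

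(2) Place a copy of $V$ at each vertex of the Cayley tree and a copy of $E_b^*$ on each edge $\{g,gb\}$. Then $N(\Sh)$ is the cokernel of
\[
\partial\colon\bigoplus_b\A\otimes E_b^*\to\A\otimes V,\qquad g\otimes\alpha\mapsto g\otimes\pi_b^*\alpha-gb\otimes\pi_{b^{-1}}^*\alpha.
\]
The maps $\pi_h^*$ are injective, so a nonzero chain has nonzero boundary at a leaf of its support. Thus $\partial$ is injective, which gives the value of $\chi$. Next, extend each isomorphism $V_{b^{-1}}\to V_b$, $\pi_{b^{-1}}^*\alpha\mapsto\pi_b^*\alpha$, to an automorphism of $V$. This makes $V$ a module, and the identity of $V$ extends to a homomorphism $N(\Sh)\to V$.

(3) Fix an edge $\{g,gh\}$ of the axis of $u$. As $y=\lambda^{\mp k}u^{\pm k}y$ for all $k$, the element $y$ has a representative supported on either side of this edge. The difference of the two representatives is some $\partial c$. Summing $\partial c$ over the side of $g$ shows that $y\in gV_h$.
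\end{proof}

\begin{lem}\label{lem:exc}
\begin{enumerate}
\item A subsheaf $\U\le\Sh$ induces a surjection $N(\Sh)\to N(\U)$, and $\chi(N(\U))\ge\chi(\U)$. Hence $N(\Sh)\cong N_Q$ implies $\exc(\Sh)\le m-\rho(Q)$.
\item The quantity $\exc$ is additive in direct sums, and is unchanged by algebraic field extensions.
\item If $K=\mathbb{F}_q$, then $\log|U|-\sum_b\log|U_b|\le\exc(\Sh)\log q$ for all additive subgroups $U\le W$ and $U_b\le E_b$ with $\pi_{b^{\pm1}}U\le U_b$.
\end{enumerate}
\end{lem}

\begin{proof}
The surjection is induced by $W^*\to U^*$, and $N(\U)$ has $\dim U$ generators and $\sum\dim U_b$ relations. Now (1) follows from Proposition \ref{prop:atoms}.

For $\U\le\Sh\oplus\Sh'$, the number $\chi(\U)$ is the sum of $\chi(\U\cap\Sh')$ and of $\chi$ of the projection to $\Sh$. This gives additivity. A subsheaf over an extension of degree $d$ is, over $K$, a subsheaf of $\Sh^{\oplus d}$ with $d$ times the value of $\chi$. This proves (2).

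The left side of (3) is a modular function on the lattice of such systems of subgroups. So it has a unique largest maximizer, which is invariant under $K^*$ and is therefore a subsheaf.
\end{proof}

\begin{prop}\label{prop:stable}
For every atom $P$ there is a stable sheaf $\Sh$ with $N(\Sh)\cong N_P$.
\end{prop}

\begin{proof}
Among the onto sheaves with $N(\Sh)\cong N_P$, choose one with $\dim W$ minimal. Then $\chi(\Sh)=0$. Let $\U\ne0$ be a subsheaf with $\chi(\U)\ge0$. By Lemma \ref{lem:exc} and Proposition \ref{prop:atoms}, we have $\chi(\U)=0$, and the map $N(\Sh)\to N(\U)$ is either an isomorphism or zero. In the first case $W^*\to U^*$ is injective, so $\U=\Sh$. In the second case the square matrix $Q_\U$ is invertible. But $Q_\Sh$ is block triangular with diagonal blocks $Q_\U$ and $Q_{\Sh/\U}$, so $N(\Sh/\U)\cong N(\Sh)$. This contradicts minimality.
\end{proof}

\subsection{The Dual of a Stable Sheaf}

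Let $\Sh$ be stable. The \emph{degree} of $w\in W$ is the number of $h\in B^\pm$ with $\pi_hw\ne0$. Every $w\ne0$ has degree at least $2$. Otherwise $w$ and its images span a subsheaf with $\chi\ge0$, which must be $\Sh$, and then either $\chi(\Sh)=1$ or $\Sh$ is not onto. In particular, $W$ embeds in $E=\bigoplus_{h\in B^\pm}E_h$, as a subspace of half the dimension.

\begin{defn}
The \emph{dual} $\Sh^*$ has vertex space $W^\perp\le E^*$ and edge spaces $E_b^*$. Its maps send $z=(z_h)$ to $z_b$ and to $-z_{b^{-1}}$, respectively.
\end{defn}

The next proposition is the finite-dimensional form of Theorem \ref{thm:duality}.

\begin{prop}\label{prop:dual}
The sheaf $\Sh^*$ is stable, and $N(\Sh^*)\cong N_{\iota(Q_\Sh)}$.
\end{prop}

\begin{proof}
It is onto because $W\cap E_h=0$ for each $h$, and $\chi(\Sh^*)=0$. Given $\U\le\Sh^*$, define $\U^\perp\le\Sh$ to have edge spaces $U_b^\perp$ and vertex space $W\cap\bigoplus_hU_h^\perp$. The latter is the annihilator of $W^\perp+\bigoplus_hU_h$. As $U\le W^\perp\cap\bigoplus_hU_h$, its dimension is at least $\dim W-2\sum_b\dim U_b+\dim U$. Hence $\chi(\U^\perp)\ge\chi(\U)$. If $\chi(\U)\ge0$, then $\chi(\U)=0$ and $\U^\perp$ is $0$ or $\Sh$, so $\U$ is $\Sh^*$ or $0$.

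A solution of $\Sh^*$ in a module $Y$ has $z_{b^{-1}}=-b^{-1}z_b$. It is therefore a family $(z_b)_{b\in B}$ with $\sum_b(\pi_b^*-b^{-1}\pi_{b^{-1}}^*)z_b=0$, that is, a kernel vector of $\iota(Q_\Sh)$. This identification is natural in $Y$.
\end{proof}

\section{An Entropy Inequality}\label{sec:entropy}

Let $\Sh$ be a sheaf over $\mathbb{F}_q$. A random variable $X\in W$ is \emph{stationary} if $\pi_bX$ and $\pi_{b^{-1}}X$ have the same law for every $b$. We study
\[
\Phi(X)=\Ent(X)-\sum_{b\in B}\Ent(\pi_bX),
\]
an expression of the type defining Bowen's $f$-invariant \cite{Bow10}. We need a conditional version as well. A \emph{stationary system} consists of $X$, a finite-valued random variable $Z$, and functions $Z_h$ of $Z$, such that $(\pi_bX,Z_b)$ and $(\pi_{b^{-1}}X,Z_{b^{-1}})$ have the same law for every $b$. Put
\[
\Phi(X\mid Z)=\Ent(X\mid Z)-\sum_{b\in B}\Ent(\pi_bX\mid Z_b).
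\]

\begin{thm}\label{thm:entropy}
Every stationary system satisfies $\Phi(X\mid Z)\le\exc(\Sh)\log q$.
\end{thm}

This resembles the discrete Brascamp--Lieb inequalities \cite{CDKSY13}, but the hypothesis here is weaker: we test only subspaces which match at the two ends of each edge. The proof uses Ar{\i}kan's polarization \cite{Ari09}, in the form for abelian groups that appears in \cite{NT16}.

\begin{proof}
Let $(X',Z')$ be an independent copy of $(X,Z)$. We form two new stationary systems. The first is $X+X'$ given $(Z,Z')$, with edge variables $(Z_h,Z_h')$. The second is $X$ given $(X+X',Z,Z')$, with edge variables $(\pi_h(X+X'),Z_h,Z_h')$. By the chain rule,
\begin{equation}\label{eq:chain}
\Ent(X+X'\mid Z,Z')+\Ent(X\mid X+X',Z,Z')=2\Ent(X\mid Z),
\end{equation}
and the same holds on each edge. Iterate, choosing one of the two systems by a fair coin at each step. The $r+1$ conditional entropies are then bounded martingales. They converge almost surely, and the expected limit of $\Phi$ is its initial value. So we may fix a sequence of choices along which they all converge and the limit of $\Phi$ is at least the initial value. We identify this limit.

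For distributions $\mu,\mu'$ on a finite abelian group, put
\[
g(\mu,\mu')=\Ent(\mu*\mu')-\tfrac12\Ent(\mu)-\tfrac12\Ent(\mu').
\]
This function is continuous, and it is nonnegative because $\Ent(\mu*\mu')\ge\max\{\Ent(\mu),\Ent(\mu')\}$. If it vanishes, strict concavity of entropy shows that $\mu$ is invariant under $\supp\mu'-\supp\mu'$, and vice versa. Then $\mu$ and $\mu'$ are uniform on cosets of the same subgroup.

Let $\mu_Z$ be the conditional law of $X$ given $Z$. By \eqref{eq:chain}, the increment of $\Ent(X\mid Z)$ in one step is $\pm\mathbb{E}\,g(\mu_Z,\mu_{Z'})$, so this expectation tends to zero along our sequence. Pass to a subsequence on which the law of $\mu_Z$ converges weakly, say to $\Pi$. Then $g$ vanishes on $\supp\Pi\times\supp\Pi$. Hence there is a single subgroup $U\le W$ such that every $\mu\in\supp\Pi$ is uniform on a coset of $U$. In particular $\Ent(X\mid Z)\to\log|U|$.

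The same argument on the edges gives subgroups $U_h\le E_h$ with $\Ent(\pi_hX\mid Z_h)\to\log|U_h|$, and $U_b=U_{b^{-1}}$ by stationarity. Since $Z_h$ is a function of $Z$,
\[
\Ent(\pi_hX+U_h\mid Z)\le\Ent(\pi_hX+U_h\mid Z_h)\to0,
\]
where $\pi_hX+U_h$ denotes the coset. The left side tends to $\log|(\pi_hU+U_h)/U_h|$, so $\pi_hU\le U_h$. Thus $\Phi$ tends to $\log|U|-\sum_b\log|U_b|$, and Lemma \ref{lem:exc}(3) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:rank}}\label{sec:rank}

First let $K=\mathbb{F}_q$. The \emph{type} of a map $x\colon\{1,\dots,n\}\to W$ is the function $\nu(w)=|x^{-1}(w)|$. Write $\nu_h$ for its push-forward to $E_h$, and $M(\nu)$ for the multinomial coefficient $n!/\prod_w\nu(w)!$. The map $x$ can satisfy \eqref{eq:sol} only if $\nu$ is stationary, meaning that $\nu_b=\nu_{b^{-1}}$ for all $b$. In that case it does so with probability $\prod_bM(\nu_b)^{-1}$. Therefore
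\begin{equation}\label{eq:first}
\mathbb{E}\,|\Sol(\Sh,K^n)|=\sum_{\nu\text{ stationary}}T(\nu),\qquad T(\nu)=\frac{M(\nu)}{\prod_bM(\nu_b)}.
\end{equation}
The standard bounds on multinomial coefficients give
\begin{equation}\label{eq:types}
T(\nu)\le(n+1)^{\sum_b|E_b|}\,e^{n\Phi(\nu/n)},
\end{equation}
and there are at most $(n+1)^{|W|}$ types.

To treat other fields we use the following standard fact.

\begin{fact}\label{fact:spec}
Let $R$ be a finitely generated subring of a field $K$. Suppose that a first-order statement in the language of rings, with parameters in $R$, holds in $\overline K$. Then there is a homomorphism from $R$ to a finite field $k$ such that the statement holds in $\overline k$ for the images of the parameters. If $K$ has characteristic zero, one may take $k=\Fp$ for infinitely many primes $p$.
\end{fact}

Indeed, quantifier elimination gives $0\ne f\in R$ such that every homomorphism defined on $R[1/f]$ will do, and the residue fields of this ring at maximal ideals are finite. In characteristic zero, $R[1/f]$ maps to a number field, and hence to $\Fp$ for almost all primes which split completely there. Note that the nullity of a matrix cannot decrease under such a homomorphism.

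\begin{prop}\label{prop:upper}
For every sheaf $\Sh$ over any field there is $C$ such that, for $n\ge2$ and $t\ge0$,
\[
\mathbb{P}\bigl(\dim\Sol(\Sh,K^n)>\exc(\Sh)n+C\log n+t\bigr)\le2^{-t}.
\]
\end{prop}

\begin{proof}
Put $a=\exc(\Sh)$. The statement that no subsheaf has $\chi>a$ is first-order in the entries of the maps $\pi_h$, and it holds over $\overline K$ by Lemma \ref{lem:exc}(2). By Fact \ref{fact:spec} we may therefore assume that $K=\mathbb{F}_q$ and $\exc(\Sh)\le a$. Now \eqref{eq:first}, \eqref{eq:types} and Theorem \ref{thm:entropy} give
\[
\mathbb{E}\,q^{\dim\Sol(\Sh,K^n)}\le(n+1)^{|W|+\sum_b|E_b|}\,q^{an}.
\]
Apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Choose $\Sh$ with $N(\Sh)\cong N_Q$. The nullity of $Q(\sigma)$ is $\dim\Sol(\Sh,K^n)$, and $\exc(\Sh)\le m-\rho(Q)$ by Lemma \ref{lem:exc}(1). The theorem follows from Proposition \ref{prop:upper}.
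\end{proof}

We record one more consequence. The nullity of $Q_\Sh(\sigma)$ is always at least $(\dim W-\rho(Q_\Sh))n$, so Proposition \ref{prop:upper} gives:

\begin{cor}\label{cor:full}
If $\Sh$ is stable, then $Q_\Sh$ is full.
\end{cor}

\section{Equality and Conservation Laws}\label{sec:equality}

We now prepare for a count of solutions which is accurate to within $o(1)$. In this section and the next, $K=\Fp$.

\subsection{The Case of Equality}

For an onto sheaf $\Sh$, let $\G(\Sh)$ be the graph with vertex set $V\setminus\{0\}$, and with an edge labelled $b$ from $\pi_{b^{-1}}^*\alpha$ to $\pi_b^*\alpha$ for each $b\in B$ and $0\ne\alpha\in E_b^*$. Each vertex has at most one incoming and one outgoing edge with a given label. So a cycle in this graph reads a nontrivial element of $F$ which fixes a nonzero vector of $V\le N(\Sh)$.

For a finite $K$-space $W$, let $\mathcal{F}_W$ be the space of real functions on $W$ with mean zero, with the $L^2$-norm of the uniform probability measure. Write a distribution on $W$ as $(1+f)/|W|$, with $f\in\mathcal{F}_W$. Its push-forward to $E_h$ is then given by the function $f_h\in\mathcal{F}_{E_h}$ obtained by averaging $f$ over the fibers of $\pi_h$. The distribution is stationary if and only if $f$ lies in the kernel of
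\[
D\colon\mathcal{F}_W\to\bigoplus_{b\in B}\mathcal{F}_{E_b},\qquad Df=(f_b-f_{b^{-1}})_b.
\]
For $f\in\ker D$, Taylor expansion gives
\begin{equation}\label{eq:taylor}
\Phi=\chi(\Sh)\log p-\tfrac12\Psi(f)+O(\|f\|^3),\qquad \Psi(f)=\|f\|^2-\sum_b\|f_b\|^2.
\end{equation}

\begin{lem}\label{lem:hessian}
Suppose that $\G(\Sh)$ is a forest. Then $D$ is surjective, $\Psi$ is positive definite on $\ker D$, and
\[
\det(DD^*)\cdot\det(\Psi|_{\ker D})=1.
\]
\end{lem}

\begin{proof}
Complexify and use the orthonormal bases of characters. The Fourier transform $\hat f$ is a function on $V\setminus\{0\}$, and $\hat f_h=\hat f\circ\pi_h^*$. So $D$ is the incidence matrix of $\G(\Sh)$. For a forest this matrix is surjective, and its kernel consists of the functions constant on components. A component with $a$ vertices contributes the factor $a$ to $\det(DD^*)$, by the matrix-tree theorem. On the unit vector of $\ker D$ supported there, $\Psi$ takes the value $1-(a-1)/a=1/a$. Distinct components are orthogonal for $\Psi$.
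\end{proof}

\begin{prop}\label{prop:equality}
Suppose that $\exc(\Sh)=0$, and let $X$ be stationary with $\Phi(X)=0$. Let $U$ be the span of $\supp X-\supp X$. Then $\pi_bU=\pi_{b^{-1}}U$ for all $b$, and the subsheaf $\U=(U,\pi_bU)$ has $\chi(\U)=0$. If $\G(\U)$ is a forest, then $X$ is uniform on a coset of $U$.
\end{prop}

\begin{proof}
For an independent copy $X'$, the chain rule gives
\[
\Phi(X-X')+\Phi(X\mid X-X')=2\Phi(X)=0,
\]
where the edge variables in the second term are $\pi_h(X-X')$. Both terms are nonpositive by Theorem \ref{thm:entropy}, so $\Phi(X-X')=0$. Iterating, we get stationary variables $X_k\in U$, $k\ge1$, with $\Phi(X_k)=0$. If $\mu$ is the law of $X$, then the Fourier transform of the law of $X_k$ is $|\hat\mu|^{2^k}$. Hence $X_k$ converges to the uniform distribution on $U$. This distribution is therefore stationary with $\Phi=0$, which is the first assertion.

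If $\G(\U)$ is a forest, then by \eqref{eq:taylor} and Lemma \ref{lem:hessian} the uniform distribution is an isolated zero of $\Phi$ among stationary distributions on $U$. So $X_k$ is exactly uniform for large $k$. Thus $\hat\mu$ vanishes outside $U^\perp$, and $X$ is uniform on a coset of $U$.
\end{proof}

\subsection{Currents}

The following definition makes sense over any field.

\begin{defn}
A \emph{current of degree $d$} on $\Sh$ is a family of symmetric $d$-linear forms $\tau_b$ on $E_b$, $b\in B$, such that for all $w_1,\dots,w_d\in W$,
\[
\sum_{b\in B}\bigl(\tau_b(\pi_bw_1,\dots,\pi_bw_d)-\tau_b(\pi_{b^{-1}}w_1,\dots,\pi_{b^{-1}}w_d)\bigr)=0.
\]
A stable sheaf is \emph{orthogonal} if it has a nonzero current of degree $2$.
\end{defn}

Let $\Sh$ be stable and $d\ge2$. A current defines a map $\psi\colon W^{d-1}\to E^*$, whose $b$- and $b^{-1}$-components are
\[
\tau_b(\pi_bw_1,\dots,\pi_bw_{d-1},\cdot)\quad\text{and}\quad-\tau_b(\pi_{b^{-1}}w_1,\dots,\pi_{b^{-1}}w_{d-1},\cdot).
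\]
The conservation law says exactly that $\psi$ takes values in $W^\perp$, the vertex space of the dual.

\begin{lem}\label{lem:schur}
Let $\Sh$ be stable over an algebraically closed field. The currents of degree $2$ form a space of dimension at most $1$. A nonzero one consists of nondegenerate forms and gives an isomorphism $\Sh\cong\Sh^*$.
\end{lem}

\begin{proof}
For $d=2$, the map $\psi$ and the maps $\tau_b\colon E_b\to E_b^*$ form a morphism $\Sh\to\Sh^*$. The values of $\chi$ on its kernel and image are nonpositive and add up to zero. Both sheaves are stable, so the morphism is zero or an isomorphism. Given two isomorphisms, some nontrivial linear combination of them is singular, hence zero.
\end{proof}

For the rest of this section and the next, we make the following assumption.
\begin{equation}\label{eq:star}
\begin{gathered}
\Sh\text{ is a sheaf over }\Fp\text{ which is stable over }\overline{\Fp},\\
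\text{and both }\G(\Sh)\text{ and }\G(\Sh^*)\text{ are forests.}
\end{gathered}
\end{equation}
Let $W_0=\{w\in W:\pi_bw=\pi_{b^{-1}}w\text{ for all }b\}$ be the space of constant solutions, and put $s=\dim W_0$. Let $\omega=1$ if $\Sh$ is orthogonal, and $\omega=0$ otherwise.

\begin{prop}\label{prop:currents}
Every current of degree $d\ge3$ on $\Sh$ is zero.
\end{prop}

\begin{proof}
Let $Y$ be uniform on $W^{d-1}$, and consider $X=(Y,\psi(Y))$ in the sheaf $\Sh^{\oplus(d-1)}\oplus\Sh^*$. This sheaf has $\exc=0$. The image of $\psi(Y)$ in the edge space at $h$ is a function of $\pi_hY$, and it is the same function for $h=b$ and $h=b^{-1}$. So $X$ is stationary, and $\Phi(X)=\Phi(Y)=0$.

Let $\U$ be given by Proposition \ref{prop:equality}. As $\psi(0)=0$, the space $U$ contains the graph of $\psi$. So $\U$ projects onto $\Sh^{\oplus(d-1)}$, and $\chi(\U\cap\Sh^*)=0$. By Proposition \ref{prop:dual}, this intersection is $\Sh^*$ or $0$.

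In the first case $\U$ is the whole direct sum. Its graph is a forest, since a cycle would project to a closed reduced path in the graph of some summand. Then $X$ is uniform on $W^{d-1}\oplus W^\perp$, which is absurd. In the second case $U$ is the graph of a linear map, so $\psi$ is linear. But $\psi$ is multilinear in $d-1\ge2$ variables. Hence $\psi=0$, and since $\Sh$ is onto, $\tau=0$.
\end{proof}

Let $\Lambda_W\le\mathcal{F}_W$ be the lattice of functions of mean zero with values in $|W|\Z$. The map $D$ sends $\Lambda_W$ into $\bigoplus_b\Lambda_{E_b}$, and by Lemma \ref{lem:hessian} the image has finite index $I$.

\begin{prop}\label{prop:index}
We have $I\le p^{s+\omega}$.
\end{prop}

\begin{proof}
After rescaling, the map of lattices is the difference of push-forwards on integer-valued functions of sum zero. Over $\Z[1/p,e^{2\pi i/p}]$ the Fourier transform is invertible, and turns this map into the incidence matrix of a forest, which is surjective over every ring. So the cokernel is a $p$-group.

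The character group $\Theta$ of the cokernel consists of the families of functions $\theta_b\colon E_b\to\mathbb{R}/\Z$ with $\theta_b(0)=0$ and
\begin{equation}\label{eq:phase}
\sum_b\bigl(\theta_b(\pi_bw)-\theta_b(\pi_{b^{-1}}w)\bigr)=0\qquad\text{for all }w\in W.
\end{equation}
Their values lie in $p^{-k}\Z/\Z$ for some $k$. Write $\Delta_a\theta(x)=\theta(x+a)-\theta(x)$, and let $\Theta_d\le\Theta$ consist of the families killed by every product of $d+1$ difference operators. Then $\Theta_0=0$. Also $\Theta_d=\Theta$ for large $d$, because the augmentation ideal of $(\Z/p^k)[E_b]$ is nilpotent.

For $\theta\in\Theta_d$, the function $\Delta_{a_1}\cdots\Delta_{a_d}\theta_b$ is a constant $\tau_b(a_1,\dots,a_d)$. It is symmetric and additive in each variable, so it takes values in $p^{-1}\Z/\Z\cong\Fp$. Taking $d$ differences in \eqref{eq:phase} shows that $\tau$ is a current. Thus $\Theta_d/\Theta_{d-1}$ embeds in the space of currents of degree $d$.

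The currents of degree $1$ form the kernel of the transpose of the square matrix $(\pi_b-\pi_{b^{-1}})_b$, so there are $p^s$ of them. There are $p^\omega$ currents of degree $2$ by Lemma \ref{lem:schur}, and there are no nonzero ones of higher degree by Proposition \ref{prop:currents}.
\end{proof}

\section{Counting Kernel Vectors}\label{sec:count}

\begin{thm}\label{thm:count}
Under assumption \eqref{eq:star}, the expected number of non-constant elements of $\Sol(\Sh,\Fp^n)$ is at most $p^{s+\omega}+o(1)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:equality} and stability, the only stationary distributions with $\Phi=0$ are the point masses at elements of $W_0$ and the uniform distribution on $W$. Outside any fixed neighborhoods of these, $\Phi$ is bounded above by a negative constant, by compactness. By \eqref{eq:types}, such types contribute $o(1)$ to \eqref{eq:first}. Two regimes remain.

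\smallskip
\noindent\textbf{Nearly constant solutions.} After subtracting a constant solution, we must count the solutions $x$ with exactly $k$ nonzero values, where $1\le k\le\delta n$. Let $k_b\le k$ be the number of $i$ with $\pi_bx(i)\ne0$. We claim that
\begin{equation}\label{eq:sparse}
\sum_bk_b\ge(1+c)k
\end{equation}
for a constant $c=c(\Sh)>0$.

Consider the subgraph of the Schreier graph formed by the vertices and edges carrying nonzero values. It has $k$ vertices and $\sum_bk_b$ edges. The degree of a vertex $i$ is the degree of $x(i)$, which is at least $2$. Take a non-backtracking path through vertices of degree $2$. The value at its $j$-th vertex has exactly two nonzero components, say $a_{j-1}\in E_{h_{j-1}^{-1}}$ and $a_j\in E_{h_j}$, with $h_j\ne h_{j-1}^{-1}$.

The vertices of $\G(\Sh^*)$ are the nonzero elements of $(W^\perp)^*=E/W$. Write $[a]_h$ for the class of an element $a$ of the summand $E_h$. By the definition of $\Sh^*$, an edge joins $[a]_h$ to $-[a]_{h^{-1}}$ whenever $a\neq0$. Our path gives $[a_j]_{h_j}=-[a_{j-1}]_{h_{j-1}^{-1}}$, so these classes form a non-backtracking path in the forest $\G(\Sh^*)$. This forest has $|W|-1$ vertices. Hence the original path has fewer than $|W|$ vertices, and in particular no component of the subgraph is a cycle.

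If $k'$ vertices have degree at least $3$, it follows that $k\le(1+r|W|)k'$. Since $\sum_bk_b-k\ge k'/2$, this proves \eqref{eq:sparse}.

Now $M(\nu_b)\ge\binom n{k_b}\ge(n/k)^{k_b}$. So the expected number of solutions with $k$ nonzero values is at most
\[
\binom nk|W|^k(k/n)^{(1+c)k}\le\bigl(e|W|(k/n)^c\bigr)^k.
\]
Choose $\delta$ with $e|W|\delta^c\le\frac12$. The sum over $1\le k\le\delta n$ is then $o(1)$, by dominated convergence.

\smallskip
\noindent\textbf{Nearly uniform solutions.} Write $\nu/n=(1+f)/|W|$. As $\nu$ ranges over the nearly uniform stationary types, $f$ ranges over the points near zero in a set which is either empty or a coset of $n^{-1}\Lambda_0$ in $\ker D$. Here $\Lambda_0=\Lambda_W\cap\ker D$, a lattice of rank
\[
d=\dim\ker D=(|W|-1)-\sum_b(|E_b|-1).
\]
By Stirling's formula, uniformly for small $f$,
\[
T(\nu)=(1+o(1))\,(2\pi n)^{-d/2}\,\kappa(f)\,e^{n\Phi(\nu/n)},
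\]
where $\kappa$ is continuous and
\[
\kappa(0)=\frac{|W|^{|W|/2}}{\prod_b|E_b|^{|E_b|/2}}=\frac{\covol\Lambda_W}{\prod_b\covol\Lambda_{E_b}}.
\]
The last equality holds because $\Lambda_W$ is the root lattice $A_{|W|-1}$ scaled by $|W|^{1/2}$. Splitting $\Lambda_W$ along $\ker D$ gives
\[
\covol\Lambda_0=\frac{\covol\Lambda_W\cdot\det(DD^*)^{1/2}}{\covol(D\Lambda_W)}=\frac{\kappa(0)\det(DD^*)^{1/2}}{I}.
\]
By \eqref{eq:taylor} and Lemma \ref{lem:hessian}, $\Phi$ is at most a negative multiple of $\|f\|^2$ near zero. After rescaling $f$ by $\sqrt n$, the sum of the $T(\nu)$ is a Riemann sum with a Gaussian majorant. Its upper limit is therefore at most
\[
\frac{\kappa(0)}{\covol\Lambda_0}\,(2\pi)^{-d/2}\int_{\ker D}e^{-\Psi(f)/2}\,df=\frac{I}{\bigl(\det(DD^*)\det(\Psi|_{\ker D})\bigr)^{1/2}}=I.
\]
Proposition \ref{prop:index} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:atoms}}\label{sec:proof}

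It remains to show that a non-cyclic complex atom satisfies \eqref{eq:star} modulo infinitely many primes, and to determine the parity. The forest condition involves words of unbounded length, so we first replace it by a first-order condition.

\subsection{Cyclic Atoms}

The next statement is closely related to results of \cite{EWPS24}. We include a short proof.

\begin{prop}\label{prop:cyclic}
Over any field, $u-\lambda$ is an atom whenever $1\ne u\in F$ is not a proper power and $\lambda\in K^*$.
\end{prop}

\begin{proof}
We may assume that $u$ is cyclically reduced. Since $F$ is orderable, the only left-invertible elements of $\A$ are the monomials. Suppose that $u-\lambda=f_1f_2$, where each $f_i$ has at least two terms. By Fact \ref{fact:spec} we may assume that $K$ is finite.

By Lemma \ref{lem:present}, each module $\A/\A f_i$ has a nonzero finite quotient. Also, the cycle labelled $u$ embeds in a finite Schreier graph, obtained by completing partial permutations. Choose a normal subgroup $\Gamma$ of finite index acting trivially on this graph and on the two quotients. Then neither $f_i$ is invertible in $K[F/\Gamma]$.

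Let $R=K[\Gamma/[\Gamma,\Gamma]]$, a ring of Laurent polynomials. For $f\in\A$, let $\delta(f)\in R$ be the determinant of left multiplication by $f$ on the free right $R$-module $K[F/[\Gamma,\Gamma]]$. Right multiplications by elements of $F$ are semilinear and commute with left multiplications, so $\delta(f)$ is invariant under the conjugation action of $F$ on $R$. Each $\delta(f_i)$ lies in the augmentation ideal, so it is not a unit.

Let $a$ be the order of $u$ in $F/\Gamma$. Then $\delta(u-\lambda)=\pm\prod_z(z-\lambda^a)$, with one factor for each cycle of $u$ on $F/\Gamma$. Here $z$ is the homology class of the corresponding closed path labelled $u^a$ in the Cayley graph of $F/\Gamma$. These paths are simple, by the choice of $\Gamma$. They are distinct as unoriented cycles, because $u$ is neither a proper power nor conjugate to its inverse. So the classes $z$ are primitive, and no two of them are equal or inverse.

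The factors $z-\lambda^a$ are therefore irreducible and pairwise non-associate, and $F$ permutes them transitively. Hence each $\delta(f_i)$ is divisible by all of them, which is impossible.
\end{proof}

For an onto sheaf, multiplication by $h^{-1}$ in $N(\Sh)$ restricts to the map $V_h\to V_{h^{-1}}$, $\pi_h^*\alpha\mapsto\pi_{h^{-1}}^*\alpha$.

\begin{defn}
A \emph{short loop} in an onto sheaf consists of a cyclically reduced word $h_1\cdots h_\ell$ with $1\le\ell\le\dim W$, and nonzero vectors $y_0,\dots,y_\ell\in V$, such that $y_{j-1}\in V_{h_j}$ and $y_j=h_j^{-1}y_{j-1}$ for all $j$, and $y_\ell\in Ky_0$.
\end{defn}

\begin{lem}\label{lem:loop}
Let $\Sh$ be stable over an algebraically closed field. Suppose that some nontrivial element of $F$ has an eigenvector in $N(\Sh)$. Then $N(\Sh)$ contains a module $\A/\A(u-\lambda)$ with $u,\lambda$ as in Proposition \ref{prop:cyclic}, and $\Sh$ has a short loop.
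\end{lem}

\begin{proof}
Passing to a root and conjugating, we find $y\ne0$ with $uy=\lambda y$, where $u=h_1\cdots h_\ell$ is cyclically reduced and not a proper power. By Corollary \ref{cor:full}, $\chi(N(\Sh)/\A y)\le0$, so $\chi(\A y)\ge0$. But $\A y$ is a nonzero quotient of $\A/\A(u-\lambda)$. By Propositions \ref{prop:atoms} and \ref{prop:cyclic}, it is therefore isomorphic to it.

The vectors $y_j=(h_1\cdots h_j)^{-1}y$, $0\le j<\ell$, correspond to distinct cosets of $\langle u\rangle$, so they are linearly independent. By Lemma \ref{lem:present}(3), $y_j\in V_{h_{j+1}}$. Hence $\ell\le\dim W$, and we have a short loop.
\end{proof}

\subsection{The Nullity of a Non-Cyclic Atom}

\begin{thm}\label{thm:sheaf}
Let $\Sh$ be a stable sheaf over $\C$ such that neither $\Sh$ nor $\Sh^*$ has a short loop, and let $s=\dim W_0$. With probability tending to $1$, the dimension of $\Sol(\Sh,\std)$ is $0$ if $\Sh$ is not orthogonal, and is
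\begin{equation}\label{eq:parity}
\Bigl(s(n-1)+\sum_{i=1}^r\epsilon_i\dim E_{b_i}\Bigr)\bmod2
\end{equation}
if $\Sh$ is orthogonal.
\end{thm}

\begin{proof}
Stability, the absence of short loops in $\Sh$ and $\Sh^*$, and the values of $s$ and $\omega$ are first-order properties of the entries of the maps $\pi_h$. By Fact \ref{fact:spec}, for infinitely many $p$ there is a reduction $\Sh_p$ over $\Fp$ which has all these properties over $\overline{\Fp}$. A cycle in $\G(\Sh_p)$ or $\G(\Sh_p^*)$ would give a fixed vector, and so a short loop by Lemma \ref{lem:loop}. Thus $\Sh_p$ satisfies \eqref{eq:star}.

Suppose that $\dim\Sol(\Sh,\std)\ge j$. Since $\C^n$ is the sum of $\std$ and the constants, $\dim\Sol(\Sh_p,\Fp^n)\ge s+j$. Hence there are at least $p^s(p^j-1)$ non-constant solutions modulo $p$. By Theorem \ref{thm:count} and Markov's inequality,
\[
\limsup_{n\to\infty}\mathbb{P}\bigl(\dim\Sol(\Sh,\std)\ge j\bigr)\le\frac{p^\omega}{p^j-1}.
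\]
Take $j=\omega+1$ and let $p\to\infty$. We conclude that $\dim\Sol(\Sh,\std)\le\omega$ with probability tending to $1$.

Now let $\Sh$ be orthogonal. We show that the dimension is congruent to \eqref{eq:parity} for every $\sigma$. By Lemma \ref{lem:schur} the forms $\tau_b$ are nondegenerate. Give $E$ the form which is $\tau_b$ on the summand $E_b$ and $-\tau_b$ on the summand $E_{b^{-1}}$, and tensor it with the standard symmetric bilinear form on $\std$. Then $\Sol(\Sh,\std)$ is the intersection of two isotropic subspaces of half the dimension in $E\otimes\std$:
\[
\mathcal{L}=W\otimes\std\qquad\text{and}\qquad\mathcal{L}_\sigma=\{(x_h):x_b=(1\otimes\sigma_b)x_{b^{-1}}\text{ for all }b\}.
\]
For the trivial homomorphism, the intersection $\mathcal{L}\cap\mathcal{L}_1$ has dimension $s(n-1)$. In general $\mathcal{L}_\sigma=\gamma\mathcal{L}_1$, where $\gamma$ acts as $1\otimes\sigma_b$ on $E_b\otimes\std$ and trivially on $E_{b^{-1}}\otimes\std$. This is an orthogonal map of determinant $\prod_b\mathrm{sgn}(\sigma_b)^{\dim E_b}$.

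The maximal isotropic subspaces fall into two families, which are preserved by orthogonal maps of determinant $1$ and interchanged by those of determinant $-1$. The family of such a subspace is detected by the parity of the dimension of its intersection with $\mathcal{L}$. This gives \eqref{eq:parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:atoms}]
The nullity on $\std$ is $\dim\Hom(N_P,\std)$, so it depends only on $N_P$.

Suppose first that $P=u-\lambda$ is cyclic. If $\lambda$ is not a root of unity, then $P(\sigma)$ is always invertible. If $\lambda$ has order $a$, the nullity on $\std$ differs by at most $1$ from the number of cycles of $\sigma(u)$ whose length is divisible by $a$. As $u$ is not a proper power, the numbers of cycles of lengths $j=1,2,\dots$ converge jointly to independent Poisson variables with means $1/j$ \cite{Nic94,BG10}. Since $\sum_j1/(aj)$ diverges, the nullity tends to infinity in probability.

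Now let $P$ be non-cyclic, and choose $\Sh$ by Proposition \ref{prop:stable}. A short loop in $\Sh$ gives an eigenvector, so by Lemma \ref{lem:loop} it gives a submodule $\A/\A(u-\lambda)$ of $N_P$. The quotient has $\chi=0$, so this submodule is all of $N_P$, a contradiction.

By Propositions \ref{prop:atoms} and \ref{prop:dual}, $\Sh^*$ is a stable sheaf for the atom $\iota(P)$. This atom is non-cyclic too, since $\iota(u-\lambda)=u^{-1}-\lambda$. So $\Sh^*$ has no short loop either, and Theorem \ref{thm:sheaf} applies. Finally, if $\Sh$ is orthogonal then $\Sh\cong\Sh^*$ by Lemma \ref{lem:schur}, so $P$ is self-dual.
\end{proof}

\begin{example}
In Example \ref{ex:intro}(3), take $W=\C^2$, and let the four maps $\pi_h$ be the rows of $O$ and the two coordinates. They are pairwise non-proportional, so the sheaf is stable and has no short loops. It is orthogonal because $O$ is, so it is isomorphic to its dual. Here $s=0$ and $\dim E_x=\dim E_y=1$. By Theorem \ref{thm:sheaf}, the probability of invertibility tends to exactly $\frac12$.
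\end{example}

\section{Further Ensembles?}\label{sec:questions}

We end with three questions which our arguments do not answer.
\begin{enumerate}
\item \textbf{Limit laws over finite fields.} Theorem \ref{thm:count} bounds the first moment of the size of the kernel. Does the nullity of a non-cyclic atom over a finite field have a limit law of Cohen--Lenstra type, determined by its endomorphism ring and its self-duality? For regular graphs see \cite{Mes20}.
\item \textbf{Free products.} Is there an analogue of Theorem \ref{thm:atoms} for free products of finite groups? This would include polynomials in random perfect matchings.
\item \textbf{Small singular values.} For a complex atom which is neither cyclic nor self-dual, is the least singular value on $\std$ at least $n^{-C}$ with high probability?
\end{enumerate}

\begin{thebibliography}{CDKSY13}

\bibitem[Ar{\i}09]{Ari09}
E.~Ar{\i}kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inform. Theory}, 55, 2009.

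\bibitem[BC19]{BC19}
C.~Bordenave and B.~Collins. Eigenvalues of random lifts and polynomials of random permutation matrices. \emph{Ann. of Math.}, 190, 2019.

\bibitem[BG10]{BG10}
F.~Benaych-Georges. Cycles of free words in several independent random permutations with restricted cycle lengths. \emph{Indiana Univ. Math. J.}, 59, 2010.

\bibitem[BLLS14]{BLLS14}
N.~Bergeron, P.~Linnell, W.~L\"uck, and R.~Sauer. On the growth of Betti numbers in $p$-adic analytic towers. \emph{Groups Geom. Dyn.}, 8, 2014.

\bibitem[Bow10]{Bow10}
L.~Bowen. The ergodic theory of free group actions: entropy and the $f$-invariant. \emph{Groups Geom. Dyn.}, 4, 2010.

\bibitem[CDKSY13]{CDKSY13}
M.~Christ, J.~Demmel, N.~Knight, T.~Scanlon, and K.~Yelick. Communication lower bounds and optimal algorithms for programs that reference arrays, Part 1. Preprint, 2013.

\bibitem[CEGHR23]{CEGHR23}
A.~Coja-Oghlan, A.~Erg\"ur, P.~Gao, S.~Hetterich, and M.~Rolvien. The rank of sparse random matrices. \emph{Random Structures Algorithms}, 62, 2023.

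\bibitem[Coh06]{Coh06}
P.M. Cohn. \emph{Free ideal rings and localization in general rings}. Cambridge University Press, 2006.

\bibitem[EWPS24]{EWPS24}
D.~Ernst-West, D.~Puder, and M.~Seidel. Word measures on $\mathrm{GL}_n(q)$ and free group algebras. \emph{Algebra Number Theory}, 18, 2024.

\bibitem[Fri14]{Fri14}
A.~Frieze. Random structures and algorithms. In \emph{Proceedings of the International Congress of Mathematicians}, Seoul, 2014.

\bibitem[Fri15]{Fri15}
J.~Friedman. Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture. \emph{Mem. Amer. Math. Soc.}, 233, 2015.

\bibitem[HMZ23]{HMZ23}
R.~van der Hofstad, N.~M\"uller, and H.~Zhu. The rank of sparse symmetric matrices over arbitrary fields. arXiv:2301.12978, 2023.

\bibitem[Hua21]{Hua21}
J.~Huang. Invertibility of adjacency matrices for random $d$-regular graphs. \emph{Duke Math. J.}, 170, 2021.

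\bibitem[JZ19]{JZ19}
A.~Jaikin-Zapirain. The base change in the Atiyah and the L\"uck approximation conjectures. \emph{Geom. Funct. Anal.}, 29, 2019.

\bibitem[Kin94]{Kin94}
A.D. King. Moduli of representations of finite-dimensional algebras. \emph{Quart. J. Math.}, 45, 1994.

\bibitem[Lew69]{Lew69}
J.~Lewin. Free modules over free algebras and free group algebras: the Schreier technique. \emph{Trans. Amer. Math. Soc.}, 145, 1969.

\bibitem[Lin93]{Lin93}
P.~Linnell. Division rings and group von Neumann algebras. \emph{Forum Math.}, 5, 1993.

\bibitem[LLS11]{LLS11}
P.~Linnell, W.~L\"uck, and R.~Sauer. The limit of $\mathbb{F}_p$-Betti numbers of a tower of finite covers with amenable fundamental groups. \emph{Proc. Amer. Math. Soc.}, 139, 2011.

\bibitem[L\"uc94]{Luc94}
W.~L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. \emph{Geom. Funct. Anal.}, 4, 1994.

\bibitem[L\"uc16]{Luc16}
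W.~L\"uck. Survey on approximating $L^2$-invariants by their classical counterparts: Betti numbers, torsion invariants and homological growth. arXiv:1501.07446, 2016.

\bibitem[M\'es20]{Mes20}
A.~M\'esz\'aros. The distribution of sandpile groups of random regular graphs. \emph{Trans. Amer. Math. Soc.}, 373, 2020.

\bibitem[Nic94]{Nic94}
A.~Nica. On the number of cycles of given length of a free word in several random permutations. \emph{Random Structures Algorithms}, 5, 1994.

\bibitem[NT16]{NT16}
R.~Nasser and E.~Telatar. Polar codes for arbitrary DMCs and arbitrary MACs. \emph{IEEE Trans. Inform. Theory}, 62, 2016.

\bibitem[NW18]{NW18}
H.H. Nguyen and M.M. Wood. Cokernels of adjacency matrices of random $r$-regular graphs. Preprint, 2018.

\bibitem[SEWP25]{SEWP25}
M.~Seidel, D.~Ernst-West, and D.~Puder. Primitivity testing in free group algebras via duality. arXiv preprint, 2025.

\bibitem[Vu14]{Vu14}
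V.~Vu. Combinatorial problems in random matrix theory. In \emph{Proceedings of the International Congress of Mathematicians}, Seoul, 2014.

\end{thebibliography}

\end{document}
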